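\documentclass{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\sEnd}{\mathcal{E}nd\,}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Inc}{Inc}
\DeclareMathOperator{\Flag}{Flag}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
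\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Embedded components of moduli of rank 2 bundles]{Embedded components of the moduli of stable rank 2 vector bundles on $\PP^3$ via symplectic complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nilpotent structure of the moduli schemes $\cB(e,n)$, $e\in\{-1,0\}$, of stable rank 2 vector bundles on complex $\PP^3$, and of the Hilbert scheme of smooth connected space curves. We prove that the singular subschemes of these spaces satisfy Murphy's law, nilpotents included. For every singularity defined over $\mathbb{Q}$ we construct a point near which the moduli scheme is a generically reduced square-zero thickening of a smooth variety, and its nilradical is the structure sheaf of a subscheme with the given singularity, up to a smooth factor. In particular, generically smooth components of these spaces carry embedded components with arbitrary singularities and arbitrary transversal structure, as well as arbitrarily long chains of embedded components.
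\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Denote by $\cB(e,n)$, where $e\in\{-1,0\}$ and $n\ge1$, the moduli scheme whose points are the stable bundles of rank 2 on $\PP^3$ with $c_1=e$ and $c_2=n$. Denote by $\cH$ the Hilbert scheme of smooth connected curves in $\PP^3$. Since the work of R.~Hartshorne \cite{H} these schemes have been studied together by means of the Serre construction.

In 1962 D.~Mumford \cite{Mu} found a component of $\cH$ which is nowhere reduced, and many more are now known (see \cite{Na} and the references there). J.~O.~Kleppe \cite{K2} obtained such components in the moduli of stable reflexive sheaves of rank 2, and A.~Lavrov \cite{La} found another one in the moduli of semistable sheaves. Singular points of the spaces $\cB(e,n)$ were studied by V.~Ancona and G.~Ottaviani \cite{AO}. Infinite series of generically smooth components of $\cB(e,n)$ were constructed by L.~Ein \cite{Ein}, by C.~Almeida, M.~Jardim, A.~Tikhomirov and S.~Tikhomirov \cite{AJTT}, and by A.~Tikhomirov, S.~Tikhomirov and D.~Vasiliev \cite{TTV}.

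In 2006 R.~Vakil \cite{V} proved that many moduli spaces satisfy \emph{Murphy's law}: every singularity of finite type over $\mathbb{Z}$ occurs on them up to a smooth factor. In particular, Hilbert schemes of smooth curves have arbitrary non-reduced structure along their associated subvarieties, provided that the dimension of the ambient projective space is not fixed. He asked whether the law holds for curves in $\PP^3$. A part of this question concerns embedded components. Can a generically smooth component of $\cH$ or of $\cB(e,n)$ be non-reduced along a proper subscheme, and which subschemes occur? The non-reduced examples quoted above say nothing about this, since their nilpotents are present at the generic point. We are not aware of an earlier example of an embedded component of either space.

The purpose of this article is to answer this part of the question in characteristic zero. Let $Z$ be a scheme of finite type over $\mathbb{Q}$ and $z\in Z(\CC)$. The first main result, Theorem \ref{ThmA}, gives a point of some $\cB(0,n)$ at which the completed local ring is, up to a smooth factor,
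\begin{equation}\label{ring}
\Lambda[[q]]/(q^2,\ \fa q).
\end{equation}
Here $\Lambda$ is a power series ring, $\fa$ is a nonzero ideal, and $\Lambda/\fa$ is, up to a smooth factor, the completed local ring of $Z$ at $z$. Near this point $\cB(0,n)$ is generically smooth and has smooth reduction, while its singular subscheme has the singularity type of $(Z,z)$. The second main result, Theorem \ref{ThmB}, says the same for $\cB(-1,n)$ and for $\cH$. Thus Murphy's law holds for the singular subschemes of all these spaces. We do not decide whether it holds for the spaces themselves.

The proof starts, as in \cite{V}, from Mn\"ev's universality theorem \cite{LV}. We realize an incidence scheme as the locus where a morphism from a two-term complex to a symplectic bundle persists. This morphism is then made a tangent vector, with coordinate $q$, to the deformations of a symplectic complex. The symplectic form gives the equation $q^2=0$, and a grading determines the other equations. Obstructions given by cup products were used for space curves in \cite{K1}, and gradings were used to control singularities of Hilbert schemes by J.~Jelisiejew \cite{J}. To descend to rank 2 we use the monads with a symplectic or twisted symplectic middle term from \cite{AJTT} and \cite{TTV}, where their deformations were determined for certain unobstructed middle terms of rank 4.

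The article is organized as follows. In Section \ref{s2} we construct the morphism just mentioned (Proposition \ref{Prop1}). In Section \ref{s3} we replace an arbitrary symplectic complex by a stable rank 2 bundle with the same singularity type (Proposition \ref{Prop2}). Theorem \ref{ThmA} is proved in Section \ref{s4} and Theorem \ref{ThmB} in Section \ref{s5}. Section \ref{s6} lists examples.

\smallskip
\noindent\textbf{Conventions and notation}.
\begin{itemize}
\item The ground field is $\CC$, and $\cO=\cO_{\PP^3}$. Algebraic and holomorphic bundles on $\PP^3$ are identified. Hypercohomology is denoted by $\HH^i$.
\item $A$ and $A'$ are Artin local $\CC$-algebras with residue field $\CC$, and $\fm_A$ is the maximal ideal of $A$.
\item For complete local Noetherian $\CC$-algebras we write $R\sim R'$ if they become isomorphic after adjoining finitely many power series variables to each. A smooth morphism between functors of Artin rings with hulls $R$ and $R'$ gives $R\sim R'$. For completed local rings of schemes of finite type, $\sim$ is the smooth equivalence of \cite{V}, by Artin approximation.
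\item We fix a scheme $Z$ of finite type over $\mathbb{Q}$ and a point $z\in Z(\CC)$, and denote by $R_z$ the completed local ring of $Z_\CC$ at $z$. This includes all schemes of finite type over number fields.
\end{itemize}

\section{Some properties of morphisms to a symplectic bundle}\label{s2}

A symplectic bundle is a vector bundle $B$ with a nondegenerate skew-symmetric form $\omega:B\otimes B\to\cO$. This section is devoted to the following statement.

\begin{proposition}\label{Prop1}
There exist a symplectic bundle $B$ on $\PP^3$, direct sums of line bundles $L_0,L_1$, and morphisms
\[
L_1\xrightarrow{\ \beta\ }L_0\xrightarrow{\ \sigma\ }B,\qquad\sigma\beta=0,
\]
with the following properties.
\begin{itemize}
\item[(i)] $h^2(S^2B)=0$ and $h^3(\sHom(L_0,L_1))=0$.
\item[(ii)] $\sigma$ is generically surjective, and every $\sigma':L_0\to B$ with $\sigma'\beta=0$ is a scalar multiple of $\sigma$.
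\item[(iii)] There is $\dot\beta:L_1\to L_0$ such that $\sigma\dot\beta+\dot\sigma\beta\ne0$ for all $\dot\sigma:L_0\to B$.
\item[(iv)] Take any formal deformation of $B$ over a power series ring $\Lambda_B$, and denote by $B_b$ its pullback along $b:\Lambda_B\to A$. Let $P(A)$ be the set of triples $(b,\beta_A,\sigma_A)$, where
\[
L_1\otimes A\xrightarrow{\beta_A}L_0\otimes A\xrightarrow{\sigma_A}B_b
\]
is a complex lifting $(\beta,\sigma)$. Then the functor $P$ is prorepresented by a ring equivalent to $R_z$.
\end{itemize}
\end{proposition}

We first choose the bundle.

\begin{lemma}\label{simple}
For every $r\ge1$ there is a symplectic bundle $B$ of rank $2r$ on $\PP^3$ with $\End B=\CC$ and $h^2(S^2B)=0$.
\end{lemma}

\begin{proof}
Let $N_1,\dots,N_r$ be pairwise non-isomorphic null correlation bundles \cite{OSS}. They are stable, symplectic and 1-regular. Hence $N_i\otimes N_j$ is 2-regular, and $h^2(N_i\otimes N_j)=h^3(N_i\otimes N_j)=0$. By Riemann--Roch $\chi(N_i\otimes N_j)=-4$, so $h^1(N_i\otimes N_j)\ne0$.

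The orthogonal sum $B_0=\bigoplus N_i$ therefore has $h^2(S^2B_0)=0$, and its symplectic deformations are unobstructed. Choose such a deformation $B_t$ over a disc, whose Kodaira--Spencer class $\xi\in H^1(S^2B_0)$ has a nonzero component $\xi_{ij}$ in $H^1(N_i\otimes N_j)$ for all $i<j$. Suppose that the general $B_t$ is not simple. Then the direct image of the family $\sEnd B_t$ is locally free of rank at least 2, and its fibre at $0$ injects into $\End B_0=\CC^r$. So a non-scalar endomorphism $(\lambda_1,\dots,\lambda_r)$ of $B_0$ extends to first order. This forces $(\lambda_i-\lambda_j)\xi_{ij}=0$ for all $i<j$, a contradiction. By semicontinuity, a general $B_t$ has both required properties.
\end{proof}

Next we choose a configuration. The Mn\"ev--Sturmfels theorem \cite[Theorem 1.3]{LV} says that every singularity type of finite type over $\mathbb{Z}$ occurs on an incidence scheme of distinct points and distinct lines in $\PP^2$. Thus there are distinct points $\bar p_1,\dots,\bar p_l$ and distinct lines $\ell_1,\dots,\ell_m$ in the complex plane such that the deformations preserving all their incidences are prorepresented by a ring equivalent to $R_z$. (In \cite{LV} four of the points are fixed; releasing them adds the smooth factor $PGL_3$.) Up to a smooth factor we may assume that $m\ge1$ and that each point lies on one of the lines.

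Fix $p_0\in\PP^3$ and identify $\PP^2$ with the space of lines through $p_0$. Let $H_j\ni p_0$ be the plane corresponding to $\ell_j$, and let $p_i\ne p_0$ be a point on the line corresponding to $\bar p_i$. Denote by $\Inc(A)$ the set of deformations $(p^A_0,\dots,p^A_l,H^A_1,\dots,H^A_m)$ such that $p_i^A\in H_j^A$ whenever $p_i\in H_j$. Such a deformation consists of the position of $p_0$, a deformation of the plane configuration, and the positions of $p_1,\dots,p_l$ on their lines. Hence
\begin{equation}\label{inc}
\Inc\ \text{ is prorepresented by a ring equivalent to }R_z .
\end{equation}

Choose smooth conics $C_j\subset H_j$ which are pairwise disjoint and contain none of the points $p_i$. This is possible because each new conic has to avoid only finitely many points of its plane. Put
\[
Q_1=\bigoplus_{j=1}^m\cO_{H_j},\qquad Q_2=\bigoplus_{j=1}^m\cO_{C_j}\oplus\bigoplus_{i=0}^l\cO_{p_i},
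\]
and define an epimorphism $\rho:Q_1\to Q_2$ by $\rho(1_{H_j})=1_{C_j}+\sum_{p_i\in H_j}1_{p_i}$. The conics serve to keep $Q_1$ split under deformations.

\begin{lemma}\label{standard}
Let $\rho_A:Q_{1,A}\to Q_{2,A}$ be a morphism between flat deformations of $Q_1$ and $Q_2$ over $A$ which lifts $\rho$. Then there are a point $(p_i^A,H_j^A)\in\Inc(A)$, conics $C_j^A\subset H_j^A$ lifting $C_j$, and elements $x_{ij}\in1+\fm_A$ such that, up to isomorphism,
\begin{equation}\label{stform}
\begin{gathered}
Q_{1,A}=\bigoplus_j\cO_{H_j^A},\qquad Q_{2,A}=\bigoplus_j\cO_{C_j^A}\oplus\bigoplus_i\cO_{p_i^A},\\
\rho_A(1_{H_j^A})=1_{C_j^A}+\sum_{p_i\in H_j}x_{ij}1_{p_i^A}.
\end{gathered}
\end{equation}
The point of $\Inc(A)$ is determined by $Q_{2,A}$.
\end{lemma}

\begin{proof}
The sheaf $Q_{2,A}$ splits according to the connected components of its support. Since $h^1(Q_2)=0$, the generators $1_{C_j}$ and $1_{p_i}$ lift. So the summands are the structure sheaves of uniquely determined flat deformations $C_j^A$ and $p_i^A$. We have $H^0(\cO_{C_j^A})=A$. Restriction of linear forms to $C_j^A$ is a surjection $A^4\to A^3$. Its kernel is generated by a lift $h_j^A$ of an equation $h_j$ of $H_j$, and this defines the plane $H_j^A\supset C_j^A$.

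Since $h^1(Q_1)=0$, the epimorphism $\cO^m\to Q_1$ lifts over $A$. The kernel of the lift is a flat deformation of the rigid bundle $\cO(-1)^m$. Thus $Q_{1,A}$ is the cokernel of an $m\times m$ matrix $\alpha$ of linear forms over $A$, reducing to $\operatorname{diag}(h_1,\dots,h_m)$.

The composite $\cO^m\otimes A\to Q_{1,A}\to\bigoplus_j\cO_{C_j^A}$ is given by a matrix over $A$ which reduces to the identity. After a change of basis in $\cO^m\otimes A$ it is the identity. Then the entries of the $j$-th row of $\alpha$ vanish on $C_j^A$, so they are multiples of $h_j^A$. Hence $\alpha=\operatorname{diag}(h_1^A,\dots,h_m^A)\,g$ with $g\in GL_m(A)$, and $Q_{1,A}=\bigoplus\cO_{H_j^A}$.

Finally, the component $\cO_{H_j^A}\to\cO_{p_i^A}$ of $\rho_A$ is given by some $x_{ij}\in A$ with $x_{ij}h_j^A(p_i^A)=0$. If $p_i\in H_j$, then $x_{ij}\in1+\fm_A$, so $p_i^A\in H_j^A$. Otherwise $h_j^A(p_i^A)$ is a unit, so $x_{ij}=0$.
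\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop1}]
Take $B$ from Lemma \ref{simple} with $2r\ge m+3$. Choose $c$ such that $B^\vee(c)$ is globally generated and
\begin{equation}\label{h1Q}
h^1(B^\vee\otimes Q_1(c))=0.
\end{equation}
A general morphism $B\to\cO(c)^m$ is surjective, since the expected codimension of its degeneracy locus is $2r-m+1\ge4$. We obtain an epimorphism $\tau:B\to Q_1(c)$ and a flag
\[
\cI_1=\ker\tau\ \subset\ \cI_2=\ker(\rho\tau)\ \subset\ B.
\]
Let $d\gg0$, so that $B$, $\cI_1$ and $\cI_2$ are $d$-regular. In the graded module $N=\bigoplus_{k\ge d}H^0(B(k))$ consider the submodules
\begin{equation}\label{ruleI}
I'=\bigoplus_{k\ge d}H^0(\cI_1(k)),\qquad
I=I'_d\oplus I'_{d+1}\oplus\bigoplus_{k\ge d+2}H^0(\cI_2(k)).
\end{equation}
By regularity $I'$ and $I_{\ge d+2}$ have linear resolutions, and $I/I_{\ge d+2}$ is concentrated in degrees $d$ and $d+1$. So in a minimal free presentation
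\[
L_1\xrightarrow{\beta}L_0\xrightarrow{\sigma}I\to0
\]
the generators of $L_0$ have degrees $d$ or $d+2$, and those of $L_1$ have degrees $d+1$, $d+2$ or $d+3$. We use the same letters for these free modules and for the associated sheaves. Let $L_0'\subset L_0$ and $L_1'\subset L_1$ be the summands generated in degrees $d$ and $d+1$, respectively. Every morphism $L_1\to L_0$ maps $L_1'$ to $L_0'$. Since $I$ and $I'$ agree in degrees $\le d+1$, the sequence $L_1'\to L_0'\to I'\to0$ is exact.

(i) All summands of $\sHom(L_0,L_1)$ have degree at least $-3$, so its $H^3$ vanishes. The other equality holds by the choice of $B$.

(ii) The cokernel of the sheaf morphism $\beta$ is $\cI_2$, and $B/\cI_2=Q_2(c)$ is supported in dimension 1. Hence $\sigma$ is generically surjective, and $\Ext^i(Q_2(c),B)=0$ for $i\le1$. It follows that $\Hom(\cI_2,B)=\End B=\CC$.

(iii) Let $X=(L_1)_{d+1}$ and $\nu=\dim N_d$. As $\dot\beta$ varies, $\sigma\dot\beta|_X$ runs through all of $\Hom_\CC(X,I_{d+1})$. On the other hand, $\dot\sigma\beta|_X$ depends linearly on the element $\dot\sigma|_{L_0'}$ of $\Hom_\CC(I_d,N_d)$. Since $Q_1$ is a torsion sheaf, both $\dim I_d$ and $\dim I_{d+1}$ are asymptotic to $\nu$ as $d\to\infty$. Therefore $\dim X=4\dim I_d-\dim I_{d+1}$ is asymptotic to $3\nu$. The dimensions of the two spaces of homomorphisms are thus asymptotic to $3\nu^2$ and $\nu^2$, and (iii) holds for $d\gg0$.

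(iv) We have $h^1(L_0^\vee\otimes B)=0$. So $\Hom(L_0\otimes A,B_b)$ is free and commutes with base change, and $P$ is prorepresentable. Let $\Flag(A)$ be the set of pairs consisting of a point $b:\Lambda_B\to A$ and a flag $\cI_{1,A}\subset\cI_{2,A}\subset B_b$ which lifts the given flag and has $A$-flat quotients $B_b/\cI_{1,A}$ and $B_b/\cI_{2,A}$. In view of \eqref{inc} it suffices to construct smooth morphisms
\[
P\longrightarrow\Flag\longrightarrow\Inc .
\]

The second morphism is defined by applying Lemma \ref{standard} to the map $B_b/\cI_{1,A}\to B_b/\cI_{2,A}$ twisted by $\cO(-c)$. To see that it is smooth, let $A'\to A$ be a surjection, take an element of $\Flag(A)$, and suppose that its image is lifted to $\Inc(A')$. Write the quotients in the form \eqref{stform}. Lift $b$ and the $x_{ij}$ arbitrarily, and lift the conics inside the lifted planes. Formulas \eqref{stform} then define $\rho_{A'}:Q_{1,A'}\to Q_{2,A'}$. By \eqref{h1Q} the epimorphism $B_b\to Q_{1,A}(c)$ lifts to an epimorphism $\tau_{A'}$ onto $Q_{1,A'}(c)$. The kernels of $\tau_{A'}$ and $\rho_{A'}\tau_{A'}$ give the required element of $\Flag(A')$.

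For the first morphism we use an elementary fact. Let $M_1\to M_0\to M$ be a complex of finite free $A$-modules whose reduction modulo $\fm_A$ is exact at $M_0$. Then the image of $M_0$ is a direct summand of $M$. Indeed, the image of $M_1$ contains a direct summand of $M_0$ which lifts the image of the reduced map. The quotient of $M_0$ by this summand maps to $M$ with injective reduction, hence split injectively.

Let $(b,\beta_A,\sigma_A)\in P(A)$ and $N_A=\bigoplus_{k\ge d}H^0(B_b(k))$. By this fact the submodules
\[
I'_A=\sigma_A(L_0'\otimes A)\ \subset\ I_A=\sigma_A(L_0\otimes A)\ \subset\ N_A
\]
are direct summands of $N_A$ in each degree, and they lift $I'$ and $I$. Their associated sheaves $\cI_{1,A}\subset\cI_{2,A}$ form an element of $\Flag(A)$. This defines $P\to\Flag$. For $k\ge d$ and $i=1,2$, regularity and base change show that $H^0(\cI_{i,A}(k))$ is a direct summand of $(N_A)_k$ of rank $h^0(\cI_i(k))$. Comparing ranks, we see that $I'_A$ and $I_A$ are recovered from the flag by the formulas \eqref{ruleI}.

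Now suppose that this element is lifted to $\Flag(A')$. The formulas \eqref{ruleI} define an $A'$-flat graded module $I_{A'}$ lifting $I_A$. Lift $\sigma_A$ to $\sigma_{A'}:L_0\otimes A'\to I_{A'}$, which is surjective by Nakayama's lemma. By flatness $\ker\sigma_{A'}$ maps onto $\ker\sigma_A$. So $\beta_A$ lifts to a map $\beta_{A'}:L_1\otimes A'\to\ker\sigma_{A'}$. The resulting element of $P(A')$ lies over the given flag, because $\cI_{1,A'}(d)$ and $\cI_{2,A'}(d+2)$ are globally generated. Hence $P\to\Flag$ is smooth.
\end{proof}

\section{Reduction of symplectic complexes to stable rank two bundles}\label{s3}

Let $e\in\{-1,0\}$. An \emph{$e$-symplectic complex} is a bounded complex $(E,\delta)$ of vector bundles on $\PP^3$ with a morphism of complexes $\omega:E\otimes E\to\cO(e)$, such that $\omega(x,y)=-(-1)^{|x||y|}\omega(y,x)$ and $\omega$ pairs $E^i$ and $E^{-i}$ perfectly. For a complex concentrated in degree $0$, this is a symplectic bundle if $e=0$, and a twisted symplectic bundle in the sense of \cite{TTV} if $e=-1$.

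The skew-adjoint endomorphisms of $E$ form a sheaf of differential graded (dg) Lie algebras
\[
\fsp(E)\simeq S^2E(-e).
\]
Symmetric squares of complexes are always taken in the graded sense. In particular, $S^2$ of a line bundle placed in odd degree is zero. Let $\fg(E)$ be the total Dolbeault complex of $\fsp(E)$. It is a dg Lie algebra with cohomology $\HH^*(S^2E(-e))$.

For a dg Lie algebra $(\fg,D)$, denote by $\Def_\fg(A)$ the set of solutions $x\in\fg^1\otimes\fm_A$ of the Maurer--Cartan equation $Dx+\frac12[x,x]=0$, modulo gauge equivalence. We use the following standard criterion \cite[Theorem V.51]{M2}.
\begin{itemize}
\item[(S)] If a morphism $\fg\to\fg'$ is surjective on $H^1$ and injective on $H^2$, then $\Def_\fg\to\Def_{\fg'}$ is smooth.
\end{itemize}
Let $R(E)$ be the hull of $\Def_{\fg(E)}$. A rank 2 bundle $F$ with $c_1(F)=e$ is $e$-symplectic, and $\sEnd F=\fsp(F)\oplus\cO$. Since $h^1(\cO)=h^2(\cO)=0$, the ring $R(F)$ is the hull of the usual deformation functor of $F$. So for stable $F$
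\begin{equation}\label{localring}
R(F)\simeq\widehat\cO_{\cB(e,n),[F]},\qquad n=c_2(F).
\end{equation}

\begin{lemma}\label{reduction}
Let $E'$ be an $e$-symplectic complex, $U\subset E'$ an isotropic subcomplex of subbundles, and $E=U^\perp/U$. Suppose that
\begin{gather}
\HH^1(U^\vee\otimes E)=\HH^1(S^2U^\vee(e))=0,\label{van1}\\
\HH^2(\sEnd U)=\HH^2(U\otimes E(-e))=\HH^2(S^2U(-e))=0.\label{van2}
\end{gather}
Then $R(E')\sim R(E)$. This holds, in particular, if $U$ is acyclic.
\end{lemma}

\begin{proof}
Let $\fp\subset\fsp(E')$ be the dg Lie subalgebra of endomorphisms preserving $U$. The quotient $\fsp(E')/\fp$ is an extension of $S^2U^\vee(e)$ by $U^\vee\otimes E$. The natural morphism $\fp\to\fsp(E)$ is surjective, and its kernel has a filtration with factors $\sEnd U$, $U\otimes E(-e)$ and $S^2U(-e)$. By \eqref{van1} and \eqref{van2}, both morphisms
\[
\fsp(E')\longleftarrow\fp\longrightarrow\fsp(E)
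\]
are surjective on $\HH^1$ and injective on $\HH^2$. Now apply (S) to their Dolbeault complexes. If $U$ is acyclic, it is locally contractible, so all five complexes in \eqref{van1} and \eqref{van2} are acyclic.
\end{proof}

In the next proof the complex is shortened by algebraic surgery, as in \cite{R}. The rank is then lowered by the monads of \cite{AJTT} and \cite{TTV}.

\begin{proposition}\label{Prop2}
For every $e$-symplectic complex $E$ on $\PP^3$ there is a stable rank 2 bundle $F$ with $c_1(F)=e$ and $R(F)\sim R(E)$.
\end{proposition}

\begin{proof}
We describe two operations which preserve $R(E)$ up to equivalence.

(a) Suppose that $E$ is concentrated in degrees $[-t,t]$, $t\ge0$. Choose $a\gg0$, and let $s:\cO(-a)^k\to E^t$ be any morphism, with $k=1$ if $t=0$. Place $\cO(-a)^k$ in degree $t-1$ and $U=\cO(a+e)^k$ in degree $1-t$. Let
\[
E'=\cO(-a)^k\oplus E\oplus U
\]
be the orthogonal sum of $E$ and this hyperbolic pair. Give it the differential $\delta+s+s^*$, where $s^*:E^{-t}\to U$ is the transpose of $s$, with the sign that makes $s+s^*$ skew-adjoint. We have $\delta s=0$ and $s^*\delta=0$ for degree reasons. Also $s^*s=0$: for degree reasons if $t>0$, and by skew-symmetry of $\omega$ if $t=0$ and $k=1$. So $E'$ is an $e$-symplectic complex, $U$ is an isotropic subcomplex, and $U^\perp/U=E$.

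We check the hypotheses of Lemma \ref{reduction}. By Serre vanishing and duality, the bundles $E^i(a)$ have only $H^0$, and the bundles $E^i(-a-e)$ have only $H^3$. Hence
\[
\HH^2(U\otimes E(-e))=\HH^{t+1}(E(a))^k=0,\qquad
\HH^1(U^\vee\otimes E)=\HH^{2-t}(E(-a-e))^k=0.
\]
Clearly $\HH^2(\sEnd U)=0$. If $t=0$, then $U$ is a line bundle in degree 1, so $S^2U=S^2U^\vee=0$. If $t\ge1$, the two remaining groups are $H^{2t}$ and $H^{3-2t}$ of sums of line bundles on $\PP^3$, and they vanish. Thus $R(E')\sim R(E)$.

(b) Suppose that $E$ is concentrated in degrees $[-t,t]$, $t\ge1$, and that $\delta:E^{t-1}\to E^t$ is surjective. By duality $\delta$ embeds $E^{-t}$ as a subbundle of $E^{1-t}$. The acyclic subcomplex $U=E^{-t}\oplus\delta E^{-t}$ is isotropic, by degrees and because $\omega(\delta x,\delta y)=\pm\omega(x,\delta^2y)=0$. The complex $U^\perp/U$ is concentrated in degrees $[1-t,t-1]$, and $R(U^\perp/U)\sim R(E)$ by Lemma \ref{reduction}.

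For $t\ge1$, apply (a) with $s$ surjective, and then (b). This lowers $t$ by one, so we may assume that $E$ is a bundle in degree $0$. Applying (a) with $t=1$ and $s=0$ if necessary, we may also assume that its rank is at least 4.

For $a\gg0$ a general $s:\cO(-a)\to E$ then vanishes nowhere. Operation (a) with $t=0$ produces the monad
\begin{equation}\label{monad}
0\to\cO(-a)\xrightarrow{s}E\xrightarrow{s^*}\cO(a+e)\to0,
\end{equation}
and (b) replaces it by its cohomology bundle $F$, whose rank is smaller by 2.

We claim that $h^0(F)=0$ for $a\gg0$ and general $s$. By \eqref{monad}, $H^0(F)$ is the kernel of $s^*:H^0(E)\to H^0(\cO(a+e))$. Choose distinct points $x_i$ and vectors $v_i\in E|_{x_i}$ such that the functionals $w\mapsto\omega(v_i,w(x_i))$ form a basis of $H^0(E)^\vee$. For $a\gg0$ some $s$ takes at each $x_i$ a nonzero value proportional to $v_i$, and for this $s$ the kernel is zero. The condition is open, which proves the claim.

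After finitely many such steps we obtain a bundle $F$ of rank 2 with $c_1(F)=e$ and $h^0(F)=0$. Such a bundle is stable.
\end{proof}

\section{Construction of embedded components in the case of even determinant}\label{s4}

Take $B$, $\beta$ and $\sigma$ from Proposition \ref{Prop1}. Let $V$ be the complex $L_1\xrightarrow{\beta}L_0$ placed in degrees $-2,-1$, so that $V^\vee$ lies in degrees $1,2$. Consider the $0$-symplectic complex
\begin{equation}\label{bbE}
\EE=V\oplus B\oplus V^\vee,
\end{equation}
the orthogonal sum of $B$ and the hyperbolic complex $V\oplus V^\vee$. The morphism $\sigma$ is not part of its differential.

Give the summands in \eqref{bbE} the weights $-1,0,1$. Then the dg Lie algebra $\fg=\fg(\EE)$ acquires a second grading $\fg=\bigoplus_{w=-2}^2\fg_w$. For $w=-2,\dots,2$, the summand $\fg_w$ is the Dolbeault complex of
\[
S^2V,\qquad V\otimes B,\qquad\sEnd V\oplus\fsp(B),\qquad\sHom(V,B),\qquad S^2V^\vee,
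\]
respectively. We compute the cohomology that we need.

The complex $S^2V$ lies in degrees $\le-2$, so $H^2(\fg_{-2})=0$. The group $H^2(\fg_{-1})$ is Serre dual to the space of morphisms $\sigma':L_0\to B(-4)$ with $\sigma'\beta=0$. This space is zero: otherwise multiplication by quartic forms would contradict Proposition \ref{Prop1}(ii). The terms of $\sEnd V$ are sums of line bundles in degrees $-1,0,1$. So the only possible contribution to $\HH^2(\sEnd V)$ is $H^3(\sHom(L_0,L_1))$. By Proposition \ref{Prop1}(i) we obtain
\begin{equation}\label{H2neg}
H^2(\fg_w)=0,\qquad w\le0.
\end{equation}
In the same way,
\begin{equation}\label{H1V}
\HH^1(\sEnd V)=\Hom(L_1,L_0)/\{g_0\beta-\beta g_1\mid g_i\in\End L_i\}.
\end{equation}

The complex $\fg_1$ starts in degree 1, and $\fg_2$ starts in degree 2. By Proposition \ref{Prop1}(ii),
\begin{equation}\label{H1pos}
H^1(\fg_1)=\CC\sigma,\qquad H^1(\fg_2)=0.
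\end{equation}
Here $\sigma$ is regarded as the skew-adjoint endomorphism $\sigma+\sigma^*$ of $\EE$. Its square $\sigma^*\sigma:L_0\to L_0^\vee$ is, up to sign, the pullback of the form $\omega$ of $B$. It is nonzero since $\sigma$ is generically surjective. As $\fg_2$ has no nonzero coboundaries in degree 2,
\begin{equation}\label{square}
[\sigma,\sigma]\ne0\quad\text{in }H^2(\fg_2).
\end{equation}

We now recall the Kuranishi description of the hull \cite{GM}, \cite[Section 4]{M1}. Choose decompositions $\fg^i=D\fg^{i-1}\oplus H^i\oplus K^i$ in which the first two summands make up the cocycles. Let $\pr$ be the projection onto $H^i$. Let $h:\fg^2\to K^1$ be the projection onto $D\fg^1$ followed by the inverse of $D|_{K^1}$. The equations
\[
x(\xi)=\xi-\tfrac12h[x(\xi),x(\xi)],\qquad\kappa(\xi)=\pr[x(\xi),x(\xi)]
\]
define formal power series $x:H^1\to\fg^1$ and $\kappa:H^1\to H^2$, and the following holds.
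\begin{itemize}
\item[(K)] The map $\xi\mapsto x(\xi)$ is a bijection from $\{\xi\in H^1\otimes\fm_A\mid\kappa(\xi)=0\}$ onto the set of Maurer--Cartan solutions in $(H^1\oplus K^1)\otimes\fm_A$, with inverse $\pr$. The ring of formal power series on $H^1$ modulo the components of $\kappa$ is a hull of $\Def_\fg$.
\end{itemize}

We choose the decompositions compatibly with the weights and with the two summands of $\fg_0$. By \eqref{H1V} we may represent $\HH^1(\sEnd V)$ by a subspace $T\subset\Hom(L_1,L_0)$. We can now prove the first main result.

\begin{theorem}\label{ThmA}
Let $Z$ be a scheme of finite type over $\mathbb{Q}$ and $z\in Z(\CC)$. There exist a point $[F]\in\cB(0,n)$ for some $n$, a power series ring $\Lambda$ over $\CC$, and a nonzero proper ideal $\fa\subset\Lambda$, such that
\begin{equation}\label{main}
\widehat\cO_{\cB(0,n),[F]}\ \sim\ \Lambda[[q]]/(q^2,\fa q),\qquad\Lambda/\fa\ \sim\ R_z .
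\end{equation}
\end{theorem}

\begin{proof}
By Proposition \ref{Prop2} and \eqref{localring}, it is enough to show that $R(\EE)$ has this form.

Let $u$ be coordinates on $H^1(\fg_0)$. Let $y$ be homogeneous coordinates on $H^1(\fg_{-1})\oplus H^1(\fg_{-2})$, and let $q$ be the coordinate on $\CC\sigma$. By \eqref{H1pos} these are coordinates on $H^1$. Assign to each the weight of the corresponding summand. Then $x$ and $\kappa$ preserve weights. By \eqref{H2neg} we have $\kappa=\kappa_1+\kappa_2$, where $\kappa_w$ takes values in $H^2(\fg_w)$ and involves only monomials of weight $w$.

A monomial of weight 2 is divisible by $q^2$. A monomial of weight 1 is either divisible by $q^2$ or equal to $q$ times a monomial in $u$. Therefore
\[
\kappa_2=q^2\bigl([\sigma,\sigma]+\text{terms vanishing at }0\bigr),\qquad
\kappa_1\equiv q\,\varphi(u)\pmod{q^2}
\]
for some power series $\varphi$ with values in $H^2(\fg_1)$. By \eqref{square} the components of $\kappa_2$ generate the ideal $(q^2)$. Let $\fa_0\subset\CC[[u]]$ be generated by the components of $\varphi$, and put $\Lambda=\CC[[u,y]]$, $\fa=\fa_0\Lambda$. By (K),
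\[
R(\EE)=\Lambda[[q]]/(q^2,\fa q).
\]
It remains to prove that $\CC[[u]]/\fa_0\sim R_z$ and $\fa_0\ne0$.

Let $u=(\dot\beta,b)\in(T\oplus H^1(S^2B))\otimes\fm_A$. Since $[T,T]=0$ and the two summands of $\fg_0$ commute, we have $x(u)=\dot\beta+x(b)$. This is a Maurer--Cartan solution by \eqref{H2neg}. The operators $\bar\partial+x(b)$ define a formal deformation $B_b$ of $B$ over the ring $\Lambda_B$ of power series on $H^1(S^2B)$. We use this deformation to define the functor $P$ of Proposition \ref{Prop1}(iv). We claim that
\begin{equation}\label{claim}
\varphi(u)=0\iff(b,\ \beta+\dot\beta,\ \sigma_A)\in P(A)\ \text{ for some }\sigma_A .
\end{equation}

An element $\sigma_A\in\fg_1^1\otimes A$ is a $C^\infty$ morphism $L_0\to B$ with coefficients in $A$. Work over $A[\varepsilon]$, $\varepsilon^2=0$. The element $x(u)+\varepsilon\sigma_A$ satisfies the Maurer--Cartan equation if and only if $D\sigma_A+[x(u),\sigma_A]=0$. This says exactly that $\sigma_A$ is a holomorphic morphism to $B_b$ and that $\sigma_A(\beta+\dot\beta)=0$.

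If $\varphi(u)=0$, then $\kappa(u+\varepsilon\sigma)=0$, so $x(u+\varepsilon\sigma)$ is a Maurer--Cartan solution. By weights it has the form $x(u)+\varepsilon\sigma_A$ with $\sigma_A\in\fg_1^1\otimes A$ lifting $\sigma$. This gives one implication. Conversely, suppose that $\sigma_A$ is given. Since $\fg_1^0=0$, we have $\fg_1^1\subset H^1\oplus K^1$. So (K) applies to the solution $x(u)+\varepsilon\sigma_A$. Its projection to $H^1$ is $u+\varepsilon\lambda\sigma$ with $\lambda\in1+\fm_A$. Hence $\varepsilon\lambda\varphi(u)=0$, and $\varphi(u)=0$. This proves \eqref{claim}.

Let $P_T\subset P$ be the subfunctor defined by $\beta_A\in\beta+T\otimes\fm_A$. By \eqref{claim}, forgetting $\sigma_A$ gives a morphism
\begin{equation}\label{PT}
P_T\longrightarrow\Spf\CC[[u]]/\fa_0
\end{equation}
which is surjective on $A$-points for every $A$. For $(b,\beta_A,\sigma_A)\in P_T(A)$, the solutions $\sigma'$ of $\sigma'\beta_A=0$ form the kernel of a map of free $A$-modules. The reduction of this map has kernel $\CC\sigma$, so the solutions form the module $A\sigma_A$. The fibres of \eqref{PT} are therefore torsors under $1+\fm_A$. Since units lift along surjections $A'\to A$, the morphism \eqref{PT} is smooth.

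Let $\Gamma$ be the formal group of $\operatorname{Aut}L_0\times\operatorname{Aut}L_1$. It acts on $P$ and on the formal neighbourhood $Y$ of $\beta$ in $\Hom(L_1,L_0)$. Let $Y_T\subset Y$ be the formal neighbourhood of $\beta$ in $\beta+T$. By \eqref{H1V} the action map $\Gamma\times Y_T\to Y$ is surjective on tangent spaces, hence smooth. Its base change along $P\to Y$ is the action map $\Gamma\times P_T\to P$, which is therefore smooth too. Together with \eqref{PT} and Proposition \ref{Prop1}(iv), this gives $\CC[[u]]/\fa_0\sim R_z$.

Finally, suppose that $\fa_0=0$. By \eqref{claim} and the action of $\Gamma$, every first-order deformation of $\beta$ would then extend to a point of $P$ with $b=0$. This contradicts Proposition \ref{Prop1}(iii).
\end{proof}

\begin{remark}\label{meaning}\rm
We spell out what \eqref{main} means geometrically. Let $M$ be a scheme locally of finite type over $\CC$, and let $x$ be a closed point with $\widehat\cO_{M,x}\sim\Lambda[[q]]/(q^2,\fa q)$, where $\Lambda$ and $\fa$ are as in Theorem \ref{ThmA}. Let $\fn\subset\cO_M$ be the nilradical, and let $Z'\subset M$ be defined by the annihilator of $\fn$. Then near $x$:
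\begin{itemize}
\item[(1)] $M_{\rm red}$ is smooth, $\fn^2=0$, and $\fn\simeq\cO_{Z'}$;
\item[(2)] $Z'$ is a nowhere dense subscheme of $M_{\rm red}$, and $\widehat\cO_{Z',x}\sim R_z$;
\item[(3)] $Z'$ is the singular subscheme $\Sing M$, defined by the Fitting ideal of $\Omega_M$ of index $\dim_xM$;
\item[(4)] the embedded points of $M$ are exactly the associated points of $Z'$.
\end{itemize}
Indeed, the ring \eqref{ring} equals $\Lambda\oplus(\Lambda/\fa)q$. Its nilradical is $(q)$, with annihilator $(q,\fa)$. Its embedding dimension exceeds its dimension by one. So the Fitting ideal is generated by the partial derivatives of the equations, and it also equals $(q,\fa)$. All these constructions commute with completion and with adjoining power series variables, which gives (1)--(3). Assertion (4) follows from the exact sequence $0\to\cO_{Z'}\to\cO_M\to\cO_{M_{\rm red}}\to0$.
\end{remark}

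\section{Construction of embedded components in the case of odd determinant and for space curves}\label{s5}

Let $F$ be the bundle of Theorem \ref{ThmA}. For $a\gg0$ consider the $(-1)$-symplectic bundle
\[
E=F(a)\oplus F^\vee(-a-1)
\]
with the hyperbolic form. We have
\[
\fsp(E)=\sEnd F\oplus S^2F(2a+1)\oplus S^2F^\vee(-2a-1).
\]
By Serre vanishing and duality, the last two summands have $h^1=h^2=0$. Applying (S) to the subalgebra $\sEnd F$, we obtain
\begin{equation}\label{odd}
R(E)\sim R(F).
\end{equation}

For curves we use the following case of a theorem of Kleppe \cite[Theorem 1]{K2}. Let $G$ be a rank 2 bundle on $\PP^3$ with a section $s$ vanishing along a curve $C$. The functor of deformations of the pair $(G,s)$ is smooth over the deformation functor of $G$ if $h^1(G)=0$. It is smooth over the local Hilbert functor of $C$ if $h^2(G^\vee)=0$.

\begin{theorem}\label{ThmB}
Let $Z$, $z$, $\Lambda$ and $\fa$ be as in Theorem \ref{ThmA}. There exist a point $[F']\in\cB(-1,n')$ for some $n'$, and a smooth connected curve $C\subset\PP^3$, such that
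\[
\widehat\cO_{\cB(-1,n'),[F']}\ \sim\ \widehat\cO_{\cH,[C]}\ \sim\ \Lambda[[q]]/(q^2,\fa q).
\]
Consequently, every singularity defined over $\mathbb{Q}$ occurs, up to a smooth factor, on the singular subscheme of each of the schemes $\bigsqcup_n\cB(0,n)$, $\bigsqcup_n\cB(-1,n)$ and $\cH$, at a point near which the scheme is generically reduced and has smooth reduction.
\end{theorem}

\begin{proof}
The bundle $F'$ is obtained from $E$ by Proposition \ref{Prop2}. It has the required local ring by \eqref{localring} and \eqref{odd}.

For the curve, put $G=F(t)$ with $t\gg0$. Then $G$ is globally generated, $c_2(G)>0$, and $h^1(G)=h^1(G^\vee)=h^2(G^\vee)=0$. By Bertini's theorem a general section of $G$ vanishes along a smooth curve $C$. The Koszul sequence
\[
0\to\cO(-2t)\to G^\vee\to\cI_C\to0
\]
gives $h^1(\cI_C)=0$, so $C$ is connected. Kleppe's theorem gives $\widehat\cO_{\cH,[C]}\sim R(F)$. The last assertion follows from Remark \ref{meaning}.
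\end{proof}

\section{Examples of embedded components}\label{s6}

Let $M$ be any one of the schemes $\bigsqcup_n\cB(0,n)$, $\bigsqcup_n\cB(-1,n)$ and $\cH$. Let $x\in M$ be the point attached to $(Z,z)$ by Theorem \ref{ThmA} or Theorem \ref{ThmB}. In each example $x$ lies on a single irreducible component of $M$. This component is generically smooth, and its reduction is smooth at $x$. The assertions below follow from Remark \ref{meaning}.

(1) Let $Z$ be a reduced point. Then for some $k\ge1$
\[
\widehat\cO_{M,x}\sim\CC[[w_1,\dots,w_k,q]]/(q^2,qw_1,\dots,qw_k).
\]
Thus $M$ does not satisfy Serre's condition $(S_1)$.

(2) Let $Z$ be the spectrum of a local algebra of finite dimension over a number field. Then exactly one embedded component passes through $x$, and it is smooth there. Formally at $x$, the nilradical of $M$ is the structure sheaf of the product of this component with the fat point $\operatorname{Spec}R_z$. In particular, the nilradical can have any prescribed positive length at an embedded point.

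(3) Suppose that $R_z$ is a domain. Then exactly one embedded component passes through $x$. With its reduced structure it has the singularity type of $(Z,z)$. For instance, it can be non-normal, or have the singularity of the cone over an abelian surface defined over $\mathbb{Q}$, which is not Cohen--Macaulay.

(4) Let $Z\subset\mathbb{A}^k$ be defined by the ideal $\bigcap_{i=1}^k(w_1,\dots,w_i)^i$, and let $z=0$. This primary decomposition is irredundant. So $M$ has a chain $W_1\supsetneq W_2\supsetneq\dots\supsetneq W_k$ of embedded components through $x$, each of codimension one in the preceding one.

The construction gives no control of the codimension of $Z'$ in $M$, and no bound on the second Chern class of the bundles or on the degree of the curves.

\begin{thebibliography}{AJTT}

\bibitem[AJTT]{AJTT} C.~Almeida, M.~Jardim, A.~Tikhomirov, S.~Tikhomirov, \emph{New moduli components of rank 2 bundles on projective space}, arXiv:1702.06520.

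\bibitem[AO]{AO} V.~Ancona, G.~Ottaviani, \emph{On singularities of $\mathcal{M}_{\PP^3}(c_1,c_2)$}, arXiv:alg-geom/9502008.

\bibitem[E]{Ein} L.~Ein, \emph{Generalized null correlation bundles}, Nagoya Math. J. \textbf{111} (1988), 13--24.

\bibitem[GM]{GM} W.~Goldman, J.~Millson, \emph{The homotopy invariance of the Kuranishi space}, Illinois J. Math. \textbf{34} (1990), 337--367.

\bibitem[H]{H} R.~Hartshorne, \emph{Stable vector bundles of rank 2 on $\PP^3$}, Math. Ann. \textbf{238} (1978), 229--280.

\bibitem[J]{J} J.~Jelisiejew, \emph{Pathologies on the Hilbert scheme of points}, Invent. Math. \textbf{220} (2020), 581--610.

\bibitem[K1]{K1} J.~O.~Kleppe, \emph{The Hilbert scheme of space curves of small diameter}, Ann. Inst. Fourier \textbf{56} (2006), 1297--1335.

\bibitem[K2]{K2} J.~O.~Kleppe, \emph{Moduli spaces of reflexive sheaves of rank 2}, arXiv:0803.1077.

\bibitem[L]{La} A.~Lavrov, \emph{A new non-reduced moduli component of rank 2 semistable sheaves on $\PP^3$}, arXiv:2012.05611.

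\bibitem[LV]{LV} S.~H.~Lee, R.~Vakil, \emph{Mn\"ev--Sturmfels universality for schemes}, arXiv:1202.3934.

\bibitem[M1]{M1} M.~Manetti, \emph{Deformation theory via differential graded Lie algebras}, arXiv:math/0507284.

\bibitem[M2]{M2} M.~Manetti, \emph{Lectures on deformations of complex manifolds}, Rend. Mat. Appl. \textbf{24} (2004), 1--183.

\bibitem[Mu]{Mu} D.~Mumford, \emph{Further pathologies in algebraic geometry}, Amer. J. Math. \textbf{84} (1962), 642--648.

\bibitem[N]{Na} H.~Nasu, \emph{Obstructions to deforming space curves and non-reduced components of the Hilbert scheme}, Publ. RIMS \textbf{42} (2006), 117--141.

\bibitem[OSS]{OSS} C.~Okonek, M.~Schneider, H.~Spindler, \emph{Vector bundles on complex projective spaces}, Birkh\"auser, 1980.

\bibitem[R]{R} A.~Ranicki, \emph{The algebraic theory of surgery I. Foundations}, Proc. London Math. Soc. \textbf{40} (1980), 87--192.

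\bibitem[TTV]{TTV} A.~Tikhomirov, S.~Tikhomirov, D.~Vasiliev, \emph{Construction of stable rank 2 vector bundles on $\PP^3$ via symplectic bundles}, arXiv preprint, 2018.

\bibitem[V]{V} R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006), 569--590.

\end{thebibliography}

\end{document}
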